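\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Kos}{\mathsf{K}}
\newcommand{\RG}{\mathbf{R}\Gamma}
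\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Minimal models of threefold quotient singularities and moduli of $G$-constellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\subset\GL(3,\CC)$ be any finite subgroup. We prove that every minimal model $Y$ of $\CC^3/G$ is the coherent component of a moduli space of semistable $G$-constellations, and that $Y$ is a fine moduli space of stable $G$-constellations whenever it is smooth. This proves a conjecture of Jung, and it extends the Craw--Ishii conjecture from $\SL(3,\CC)$ to $\GL(3,\CC)$. We also construct a noncommutative resolution of $Y$, Morita trivial over the smooth locus, whose derived category embeds in the $G$-equivariant derived category of $\CC^3$. Both results come from a Cohen--Macaulay sheaf on $Y$ obtained by maximising a relative Hilbert polynomial. An example shows that the singularities of $Y$ need not be quotient singularities.
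\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In its most concrete form, the McKay correspondence presents a distinguished birational model of a quotient singularity as a moduli space of modules, and uses the tautological family to compare derived categories. This is well understood for surfaces and for Gorenstein threefolds. The aim of this paper is to establish it for all three-dimensional quotient singularities, where the distinguished models are the minimal models of Mori theory.

\subsection*{Minimal models as moduli spaces}
Let $G\subset\GL(V)$ be a finite subgroup, and write $X=V/G$ and $A=\CC[V]\rtimes G$. A \emph{minimal model} of $X$ is a projective birational morphism $f\colon Y\to X$ such that $Y$ is $\QQ$-factorial and terminal, and $K_Y$ is $f$-nef. A \emph{$G$-constellation} is an $A$-module that is isomorphic to the regular representation of $G$. Each stability parameter $\theta$ determines a moduli space $\cM_\theta$ of $\theta$-semistable $G$-constellations \cite{Kin94,CI04}. Its \emph{coherent component} $Y_\theta$ is the closure of the locus of free orbits, with the reduced structure.

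For a surface, the minimal model is the minimal resolution, and Ishii~\cite{Ish02} identified it with the $G$-Hilbert scheme. Craw--Ito--Karmazyn~\cite[Theorem~1.2]{CIK18} described each of its contractions over $X$ as a fine moduli space of modules over a corner of the reconstruction algebra. The surfaces that arise from $G$-constellations were determined by Ishii~\cite{Ish20} and Nimura~\cite{Nim26}.

For $G\subset\SL(3,\CC)$, the minimal models are the projective crepant resolutions. Bridgeland--King--Reid~\cite{BKR01} showed that the $G$-Hilbert scheme is one of them. The Craw--Ishii conjecture, proved by Craw--Ishii~\cite{CI04} for abelian groups and by Yamagishi~\cite{Yam22} in general, states that each of them is $\cM_\theta$ for a generic $\theta$. Jung~\cite{Jun18} conjectured that the same holds for every smooth minimal model when $G\subset\GL(3,\CC)$, and he verified this for certain abelian groups. Our first main result (see Theorems~\ref{thm:coherent}, \ref{thm:fine} and~\ref{thm:contraction}) proves Jung's conjecture and treats the singular minimal models as well:

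\begin{theorem}\label{thm:intromoduli}
Let $G\subset\GL(3,\CC)$ be a finite subgroup and let $Y$ be a minimal model of $X=\CC^3/G$. Then, as schemes over $X$:
\begin{enumerate}
\item[(i)] $Y$ is isomorphic to the coherent component $Y_\theta$ for some $\theta$;
\item[(ii)] if $Y$ is smooth, it is isomorphic to the fine moduli space $\cM_\theta$ for some generic $\theta$; and
\item[(iii)] every normal variety $Y'$, projective and birational over $X$, through which $Y\to X$ factors is isomorphic to the normalisation of $Y_\theta$ for some $\theta$.
\end{enumerate}
\end{theorem}

The group may contain pseudo-reflections. One cannot ask for $\theta$ to be generic in (i); see Example~\ref{exa:scalars}. The proofs in \cite{CI04,Yam22} start from the $G$-Hilbert scheme and reach the other crepant resolutions by crossing walls. This is not available for $\GL(3,\CC)$, because the $G$-Hilbert scheme is usually not a minimal model. We work directly on the given model $Y$, so our argument also gives a new proof of the Craw--Ishii conjecture.

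\subsection*{The derived McKay correspondence}
In dimension two, the derived category of the minimal resolution embeds in $D^b(A)$ \cite{Ish02,IU15}. For $G\subset\GL(3,\CC)$, Kawamata~\cite{Kaw18} constructed one particular \emph{maximal} $\QQ$-factorial terminalisation of $X$. It has quotient singularities, and the derived category of its canonical stack embeds in $D^b(A)$. He predicted \cite[Section~5]{Kaw18} that a suitably defined derived category of a minimal model should also occur as a semiorthogonal component. For abelian groups this follows from his work on toric varieties. In general, a minimal model need not be an orbifold (see Example~\ref{exa:nonquotient}), so one must first find the category. Our second main result (see Corollaries~\ref{cor:embedding} and~\ref{cor:CM}) provides both a category and an embedding:

\begin{theorem}\label{thm:introderived}
Let $G$ and $Y$ be as above. There is a Cohen--Macaulay sheaf $\cR$ on $Y$ with an action of $A$, whose restriction to the smooth locus is a flat family of $G$-constellations extending the family of free orbits, such that for $\Lambda:=\sEnd_Y(\cR)$:
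\begin{enumerate}
\item[(i)] the algebra $\Lambda(U)$ has global dimension three for every nonempty affine open $U\subseteq Y$; and
\item[(ii)] the functor $\RG\colon D^b(Y,\Lambda)\to D^b(A)$ is fully faithful and has a left adjoint.
\end{enumerate}
In particular, $\cE\mapsto\RG(Y,\cR\otimes\cE)$ is fully faithful on perfect complexes, so it embeds $D^b(Y)$ in $D^b(A)$ when $Y$ is smooth.
\end{theorem}

\subsection*{Main tools}
The family of free orbits extends to a reflexive sheaf on $Y$ in many ways, one for each choice of lattices along the exceptional divisors. We take $\cR$ to be the extension that maximises a relative Hilbert polynomial. The idea of improving an extension by elementary modifications goes back to Langton~\cite{Lan75}, and we borrow the word `optimal' from Chen--Sun~\cite{CS18}, who treat the blow-up of a smooth point. Families of $G$-constellations on a given resolution were studied by Logvinenko~\cite{Log08}.

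The sheaf $\cR$ has two key properties. First, $\RG(Y,\Lambda)$ has depth at least two over $X$. Second, because $K_Y$ is nef, pullback of differential forms extends to a map $\psi\colon\cR\otimes\omega_Y\to\cR\otimes\det V^*$. Kawamata~\cite[Section~2]{Kaw18} observed that a fully faithful functor gives rise to a map of this type. We argue in the opposite direction: $\psi$ splits the diagonal off the Koszul complex of $\cR$ on $Y\times Y$, and the depth estimate kills both outer cohomology sheaves of the complement. As in \cite{BKR01}, the complement is then too short to be nonzero. Finally, the same Hilbert polynomial supplies the stability parameter.

\subsection*{Notation}
We work over $\CC$. From now on $V=\CC^3$, $S=\CC[V]$ and $R=S^G$. Put $\kappa=\bigwedge^3V^*$, so that $\omega_S=S\otimes\kappa$ and $\omega_R=(S\otimes\kappa)^G$. We write $D^b(A)$ and $D^b(Y,\Lambda)$ for the bounded derived categories of finitely generated left $A$-modules and of coherent left $\Lambda$-modules.

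We fix a minimal model $f\colon Y\to X$ and a very ample line bundle $H$ on $Y$, and we use the following facts from \cite[Lemma~3.39 and Chapter~5]{KM98}. The variety $Y$ is Cohen--Macaulay and has finitely many singular points. The variety $X$ is $\QQ$-factorial and log terminal, and
\begin{equation}\label{eqn:discrepancy}
K_Y=f^*K_X-B
\end{equation}
for an exceptional $\QQ$-divisor $B$ with coefficients in $[0,1)$. An open subset of $Y$ is \emph{cofinite} if its complement is a finite set of closed points.

\section{Optimal extensions}\label{sec:optimal}
This section extends every reflexive $R$-module to a reflexive sheaf on $Y$ in a functorial way. The sheaf $\cR$ is the extension of $S$.

For a point $x\in X$ of codimension $h$, not necessarily closed, write $Y_x=Y\times_X\Spec R_x$ and let $E_x\subset Y_x$ be the fibre over $x$. Suppose that $h\in\{2,3\}$. A coherent sheaf $N$ on $Y_x$ supported on $E_x$ has a Hilbert polynomial
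\[
\chi(N\otimes H^m)=a(N)\,m^{h-1}+b(N)\,m^{h-2}+\cdots,
\]
computed using lengths over $R_x$. Its \emph{degree} is
\[
\deg N:=\big(b(N),a(N)\big)\in(\tfrac12\ZZ)^2,
\]
and we order degrees lexicographically. The degree is additive in exact sequences. If $\dim N=h-1$ then $a(N)>0$. If $\dim N\leq h-2$ then $\deg N\geq0$, with equality if and only if $N=0$, or $h=3$ and $N$ has finite length.

For a divisor $Z$ supported on $E_x$ and a Weil divisor $D$, put $\langle Z,D\rangle=Z\cdot D\cdot H^{h-2}$. When $h=2$, the scheme $Y_x$ is a regular surface. When $h=3$, both the degree and the pairing can be computed on a general member of $|H|$. This is a smooth surface that avoids any given finite set, so $\deg N$ depends only on the restriction of $N$ to a cofinite open set. In both cases the pairing is negative definite on divisors supported on $E_x$. For $Z\geq0$, Riemann--Roch gives
\begin{gather}
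b\big(\cO(D)/\cO(D-Z)\big)=\big\langle Z,D-\tfrac12(Z+K_Y)\big\rangle,\label{eqn:RR}\\
b(N\otimes\omega_Y)=b(N)+\langle[N],K_Y\rangle\geq b(N),\label{eqn:twist}
\end{gather}
where $[N]$ is the divisorial cycle of $N$. The inequality holds because $K_Y$ is $f$-nef.

Let $M$ be a finitely generated reflexive $R$-module. An \emph{extension} of $M$ is a coherent reflexive subsheaf $\cL$ of the constant sheaf $M\otimes_R\CC(X)$ on $Y$ that coincides with $M$ where $f$ is an isomorphism. It is determined by its stalks at the exceptional prime divisors, and these may be any lattices. If $j\colon Y_x\setminus E_x\to Y_x$ is the inclusion, then
\[
\cH^1_x(\cL):=j_*j^*(\cL|_{Y_x})\big/\cL|_{Y_x}
\]
is the first local cohomology sheaf of $\cL$ along $E_x$. Since $\cL$ is reflexive, every nonzero coherent subsheaf of $\cH^1_x(\cL)$ has dimension $h-1$.

\begin{definition}
An extension $\cL$ is \emph{optimal} if for every $x\in X$ of codimension two or three:
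\begin{enumerate}
\item[(Q)] every coherent quotient of $\cL|_{Y_x}$ supported on $E_x$ has degree $\geq0$; and
\item[(S)] every nonzero coherent subsheaf of $\cH^1_x(\cL)$ has degree $<0$.
\end{enumerate}
\end{definition}

Both conditions pass to direct summands and to finite direct sums.

\begin{lemma}\label{lem:existence}
Every finitely generated reflexive $R$-module has an optimal extension.
\end{lemma}

\begin{proof}
Conditions (Q) and (S) are automatic unless $E_x$ contains a divisor, which happens for finitely many $x$. Starting from any extension, we change the lattices along the divisors in $E_x$ for one such $x$ at a time, beginning with those of codimension two. No step affects the sheaf on $Y_{x'}$ for a point $x'$ treated earlier.

Fix $x$, and let $\cL_0$ be the current sheaf on $Y_x$. Consider all coherent subsheaves $\cL$ of the constant sheaf that agree with $\cL_0$ off $E_x$, and put
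\[
\delta(\cL)=\deg\big(\cL/(\cL\cap\cL_0)\big)-\deg\big(\cL_0/(\cL\cap\cL_0)\big).
\]
Then $\delta(\cL)-\delta(\cL')=\deg(\cL/\cL')$ whenever $\cL'\subseteq\cL$. We claim that $\delta$ attains a maximum.

A full flag in $M\otimes_R\CC(X)$ filters each $\cL$ with torsion-free quotients $\cL^i$ of rank one. We have $\delta(\cL)=\sum_i\delta(\cL^i)$, where $\cL^i$ is compared with $\cL_0^i$. Write $(\cL_0^i)^{\vee\vee}=\cO(D_i)$. Then $(\cL^i)^{\vee\vee}=\cO(D_i+Z_i)$ for a divisor $Z_i$ supported on $E_x$, not necessarily effective. For any such divisor $Z$, let $\cL^i_Z\subseteq\cO(D_i+Z)$ be the subsheaf of sections that lie in $\cL_0^i$ off $E_x$. Then $\cL^i\subseteq\cL^i_{Z_i}$, and the quotient has dimension at most $h-2$.

The quotient $\cO(D_i+Z)/\cL^i_Z$ is supported in codimension at least two and has no associated point in $E_x$. Hence its support meets $E_x$ in codimension at least three, and it can be ignored when computing degrees. By \eqref{eqn:RR}, the first component of $\delta(\cL)$ is therefore at most
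\[
c+\sum_i\big\langle Z_i,D_i+\tfrac12(Z_i-K_Y)\big\rangle
\]
for a constant $c$, while the second component is determined by the $Z_i$. By negative definiteness, the first component is bounded above, and it is non-negative for only finitely many tuples $(Z_i)$. It lies in $\frac12\ZZ$ and $\delta(\cL_0)=0$, so the claim follows.

Passing to the double dual does not decrease $\delta$, so some reflexive $\cL$ attains the maximum. Comparing $\cL$ with smaller sheaves gives (Q). Comparing it with larger sheaves gives $\deg N\leq0$ for every nonzero coherent $N\subseteq\cH^1_x(\cL)$, and the inequality is strict because $a(N)>0$.
\end{proof}

\begin{lemma}\label{lem:functorial}
Let $\cL$ and $\cL'$ be optimal extensions of $M$ and $M'$.
\begin{enumerate}
\item[(i)] Let $W\subseteq Y$ be cofinite and let $x\in X$ have codimension two or three. Every map from $\cL$ or $\cL\otimes\omega_Y$ to $\cH^1_x(\cL')$ that is defined over $W_x=W\cap Y_x$ is zero.
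\item[(ii)] Every $R$-linear map $M\to M'$ extends uniquely to a map $\cL\to\cL'$, and every $R$-linear map $M\otimes_R\omega_R\to M'$ extends uniquely to a map $\cL\otimes\omega_Y\to\cL'$.
\end{enumerate}
In particular, the optimal extension is unique.
\end{lemma}

\begin{proof}
For (i), we may remove the singular points from $W$, because the target has no sections supported at closed points of $Y$. Extend the image to a coherent subsheaf $N\subseteq\cH^1_x(\cL')$. There is a quotient $N_1$ of $\cL|_{Y_x}$, supported on $E_x$, such that $N$ agrees with $N_1$ or with $N_1\otimes\omega_Y$ over $W_x$. By \eqref{eqn:twist} and (Q) we have $\deg N\geq\deg N_1\geq0$, so $N=0$ by (S).

For (ii), it suffices to show that the given rational map is regular along every prime divisor, since $\cL'$ is reflexive. This is clear for divisors that are not exceptional. If $x$ has codimension two, the map is regular on $Y_x\setminus E_x$. It therefore induces a map to $\cH^1_x(\cL')$, which is zero by (i), so it is regular on $Y_x$. The same argument now applies to the closed points $x$.
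\end{proof}

\begin{lemma}\label{lem:canonical}
The optimal extensions of $R$ and $\omega_R$ are $\cO_Y$ and $\omega_Y$ respectively.
\end{lemma}

\begin{proof}
Let $Z>0$ be an integral divisor supported on $E_x$. We claim that
\begin{equation}\label{eqn:twoineq}
\langle Z,Z-K_Y\rangle<0\qquad\text{and}\qquad\langle Z,Z+K_Y\rangle<0.
\end{equation}
The first inequality holds because $K_Y$ is $f$-nef. For the second, write the divisor from \eqref{eqn:discrepancy} as $B=B'+B''$, where $B'$ is supported on $Z$ and $B''$ has no component in common with $Z$. The coefficients of $B$ are less than one, so $Z'=Z-B'$ is effective and has the same support as $Z$. Hence
\begin{align*}
\langle Z,Z+K_Y\rangle&=\langle Z,Z'\rangle-\langle Z,B''\rangle\leq\langle Z',Z'\rangle+\langle Z',B'\rangle\\
&=\langle Z',Z'\rangle-\langle Z',K_Y\rangle-\langle Z',B''\rangle<0.
\end{align*}

Now let $D\in\{0,K_Y\}$. A quotient of $\cO(D)$ supported on $E_x$, with cycle $Z$, surjects onto $\cO(D)/\cO(D-Z)$. A coherent subsheaf of $\cH^1_x(\cO(D))$ with cycle $Z$ embeds in $\cO(D+Z)/\cO(D)$. The kernel in the first case, and the cokernel in the second, have dimension at most $h-2$ and so have degree $\geq0$. Thus (Q) and (S) follow from \eqref{eqn:RR} and \eqref{eqn:twoineq}.
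\end{proof}

Let $\cR$ be the optimal extension of $S$, and let $\Lambda=\sEnd_Y(\cR)$. By Lemma~\ref{lem:functorial}, the algebra $A$ acts on $\cR$, with $R$ acting through $\cO_Y$. We collect the properties that will be needed.

\begin{proposition}\label{prop:R}
\begin{enumerate}
\item[(i)] We have $\cR^G=\cO_Y$ and $(\cR\otimes\kappa)^G=\omega_Y$.
\item[(ii)] Pullback of forms $S\otimes_R\omega_R\to\omega_S$ extends to an $A$-linear map $\psi\colon\cR\otimes\omega_Y\to\cR\otimes\kappa$, which restricts to the identity of $\omega_Y$ on $G$-invariants.
\item[(iii)] If $W\subseteq Y$ is cofinite and $x\in X$ has codimension $h\geq1$, then $H^i_{E_x}(W_x,\Lambda)=0$ for $i<\min(2,h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The summands in (i) are optimal extensions of $R$ and $\omega_R$, so Lemma~\ref{lem:canonical} applies. Part (ii) follows from Lemma~\ref{lem:functorial}(ii). In (iii), the case $i=0$ holds because $\Lambda$ is torsion-free. For $h\geq2$, the group $H^1_{E_x}(W_x,\Lambda)$ is the space of sections over $W_x$ of $\cH^1_x(\Lambda)\subseteq\sHom(\cR,\cH^1_x(\cR))$, which is zero by Lemma~\ref{lem:functorial}(i).
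\end{proof}

\section{A resolution of the diagonal}
We now show that the Koszul complex of $\cR$ resolves the diagonal of $(Y,\Lambda)$, and we deduce Theorem~\ref{thm:introderived}.

Let $N$ be a right $A$-module and $N'$ a left $A$-module. The Koszul bimodule resolution of $A$ computes $N\Lotimes_AN'$ by a complex $\Kos(N,N')$ whose term in degree $-i$ is
\[
\big(N\otimes{\textstyle\bigwedge^i}V^*\otimes N'\big)_G,\qquad 0\leq i\leq3.
\]
The actions of $R$ through $N$ and through $N'$ agree on cohomology. For finite-dimensional left modules $F$ and $F'$, we have
\begin{equation}\label{eqn:ends}
H^0\Kos(F^*,F')=\Hom_A(F',F)^*,\qquad H^{-3}\Kos(F^*,F')=\Hom_A(F,F'\otimes\kappa),
\end{equation}
and the self-duality of the Koszul complex gives
\begin{equation}\label{eqn:selfdual}
\Kos(F^*,F')^*[3]\cong\Kos(F'^*,F\otimes\kappa^{-1}).
\end{equation}
We use the same notation for sheaves with an action of $A$, taking external tensor products. Then \eqref{eqn:selfdual} also holds for vector bundles.

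For $\xi\in\{1,\kappa^{-1}\}$, consider the complex
\[
\cK_\xi:=\Kos(\Lambda,\Lambda\otimes\xi)
\]
on $Y\times Y$, where $\xi$ twists the left action of $A$. Its cohomology is supported on $Y\times_XY$. It is a complex of bimodules, with $\Lambda$ acting on the left of the first factor and on the right of the second, and $\cH^0(\cK_\xi)$ is generated as a bimodule by the global section $1\otimes1$. Let $\Delta$ denote the diagonal. There are bimodule maps
\begin{align*}
\mu_1&\colon\cK_1\longrightarrow\Delta_*\Lambda,&\lambda\otimes\lambda'&\longmapsto\lambda\circ\lambda',\\
\mu_{\kappa^{-1}}&\colon\cK_{\kappa^{-1}}\longrightarrow\Delta_*\sHom(\cR\otimes\omega_Y,\cR),&\lambda\otimes\lambda'&\longmapsto\lambda\circ\psi\circ(\lambda'\otimes1),
\end{align*}
where we regard $\psi$ as an $A$-linear map $(\cR\otimes\kappa^{-1})\otimes\omega_Y\to\cR$.

The next lemma takes the place of a vanishing theorem for the higher cohomology of $\Lambda$.

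\begin{lemma}\label{lem:summand}
Let $W_1,W_2\subseteq Y$ be cofinite. Suppose that $\cK_\xi|_{W_1\times W_2}\cong P\oplus P'$ in the derived category, and that the induced decomposition of $\cH^0$ is one of bimodules. If the support of $P$ does not dominate $X$, then $\cH^0(P)=0$.
\end{lemma}

\begin{proof}
Let $C_1$ and $C_2$ be \v{C}ech complexes that compute $\RG(W_1,\Lambda)$ and $\RG(W_2,\Lambda\otimes\xi)$. By the K\"unneth formula,
\[
\RG(W_1\times W_2,\cK_\xi)=\Kos(C_1,C_2)=C_1\Lotimes_AC_2.
\]
Thus $C:=\RG(W_1\times W_2,P)$ is a direct summand of $C_1\Lotimes_AC_2$ in the derived category of $R$-modules, and its cohomology is torsion.

Suppose that $C\neq0$. Let $H^i(C)$ be its lowest nonzero cohomology module, and let $x$ be an associated prime of this module, of height $h\geq1$. Write $\RG_x$ for localisation at $x$ followed by local cohomology at the maximal ideal. Then $H^i(\RG_xC)\neq0$. On the other hand, $\RG_x$ is given by tensoring with an idempotent complex of flat $R$-modules, and $R$ is central in $A$, so
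\[
\RG_x\big(C_1\Lotimes_AC_2\big)\cong\RG_xC_1\Lotimes_{A_x}\RG_xC_2.
\]
By Proposition~\ref{prop:R}(iii), both factors have cohomology in degrees $\geq\min(2,h)$. The algebra $A_x=S_x\rtimes G$ has global dimension $h$. Hence
\[
i\geq2\min(2,h)-h\geq1,
\]
where the last inequality holds because $1\leq h\leq3$.

It follows that $H^0(W_1\times W_2,P)=0$. The section $1\otimes1$ lifts to $H^0(W_1\times W_2,\cK_\xi)$, so its component in $\cH^0(P)$ is zero. This component generates $\cH^0(P)$ as a bimodule.
\end{proof}

Let $Y^\circ$ be the cofinite open set on which $Y$ is smooth and $\cR$ is locally free, and put $\Sigma=Y\setminus Y^\circ$.

\begin{proposition}\label{prop:smoothpart}
Both maps $\mu_\xi$ are quasi-isomorphisms on $Y^\circ\times Y^\circ$.
\end{proposition}

\begin{proof}
We work on $Y^\circ\times Y^\circ$. Here $Q_\xi:=\Kos(\cR^\vee,\cR\otimes\xi)$ is a complex of vector bundles in degrees $[-3,0]$, and $\cK_\xi=Q_\xi\otimes(\cR\boxtimes\cR^\vee)$. The maps $\mu_\xi$ are obtained by tensoring the pairings
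\[
\tau_1\colon Q_1\longrightarrow\cO_\Delta,\qquad\tau_{\kappa^{-1}}\colon Q_{\kappa^{-1}}\longrightarrow\Delta_*\omega_Y^{-1}
\]
with $\cR\boxtimes\cR^\vee$. Let $\DD$ be the functor $(-)^\vee[3]$ followed by the exchange of the two factors. Then $\DD Q_{\kappa^{-1}}\cong Q_1$ by \eqref{eqn:selfdual}. Also $\DD(\Delta_*\omega_Y^{-1})\cong\cO_\Delta$, because the normal bundle of the diagonal has determinant $\omega_Y^{-1}$. We obtain a morphism
\[
\sigma:=\DD\tau_{\kappa^{-1}}\colon\cO_\Delta\longrightarrow Q_1.
\]

The composite $\tau_1\sigma$ is a regular function on $Y^\circ$, and we claim that it is a nonzero constant. It suffices to compute over the open set $X^\circ\subseteq X$ over which $f$ is an isomorphism and $G$ acts freely. Let $V^\circ\to X^\circ$ be the \'etale cover, and let $x_1,x_2,x_3$ be coordinates on $V$. On $V^\circ\times V^\circ$, the complex $Q_\xi$ is the direct sum of the Koszul complexes of the graphs of the elements of $G$. Near the diagonal only the Koszul complex of the functions $x_i\otimes1-1\otimes x_i$ contributes. On this summand $\tau_1$ is the augmentation, and so is $\tau_{\kappa^{-1}}$ once $\omega_Y$ is trivialised by $dx_1\wedge dx_2\wedge dx_3$. Up to a constant, the self-duality of this Koszul complex induces the trivialisation of $\cO_\Delta^\vee[3]$ given by the same coordinates. This proves the claim, and it also shows that both maps $\tau_\xi$ are quasi-isomorphisms over $X^\circ$.

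We conclude that
\[
Q_1\cong\cO_\Delta\oplus P\qquad\text{and}\qquad Q_{\kappa^{-1}}\cong\Delta_*\omega_Y^{-1}\oplus\DD P,
\]
where the maps $\tau_\xi$ are the first projections and $P$ vanishes over $X^\circ$. After tensoring with $\cR\boxtimes\cR^\vee$, Lemma~\ref{lem:summand} applies to both decompositions and gives $\cH^0(P)=\cH^0(\DD P)=0$. As a summand of $Q_1$, the complex $P$ has Tor-amplitude in $[-3,0]$, and these two vanishings improve this to $[-2,-1]$. So $P$ is locally a two-term complex of vector bundles. It is exact off $Y\times_XY$, which has dimension at most four and hence codimension at least two. A map of vector bundles on a smooth variety that is invertible in codimension one is invertible, so $P=0$.
\end{proof}

\begin{theorem}\label{thm:diagonal}
Both maps $\mu_\xi$ are quasi-isomorphisms off $\Sigma\times\Sigma$. On the whole of $Y\times Y$, the complex $\cK_\xi$ has cohomology only in degree zero, and $\mu_\xi$ is injective on $\cH^0$. In particular, $\mu_1$ is a quasi-isomorphism.
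\end{theorem}

\begin{proof}
By Proposition~\ref{prop:smoothpart}, the restriction of $\cK_\xi$ to $Y\times Y^\circ$ is supported on the disjoint union of the closed sets $\Delta(Y^\circ)$ and $\Sigma\times Y^\circ$, so it splits canonically. The second summand is
\[
P=\Kos\big(\RG_\Sigma\Lambda,\ \Lambda|_{Y^\circ}\otimes\xi\big),
\]
and $\cH^0(P)=0$ by Lemma~\ref{lem:summand}. Since $\Lambda$ is reflexive, the modules $N=H^i_\Sigma(\Lambda)$ vanish for $i<2$, and they are torsion over $R$. For any such $N$, the sheaf $\cH^{-3}\Kos(N,\Lambda|_{Y^\circ}\otimes\xi)$ is a subsheaf of the torsion-free $\cO_{Y^\circ}$-module $N\otimes\Lambda|_{Y^\circ}$. It is also torsion, because the two actions of $R$ agree on cohomology, so it is zero. Therefore $P$ has no cohomology in negative degrees, and $P=0$. The same argument applies on $Y^\circ\times Y$, and the first statement follows.

For $y,y'\in\Sigma$, the complex
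\[
\RG_{(y,y')}\cK_\xi=\Kos(\RG_y\Lambda,\ \RG_{y'}\Lambda\otimes\xi)
\]
has cohomology in degrees $\geq2+2-3=1$. The local cohomology of the target of $\mu_\xi$ at $(y,y')$ also lies in degrees $\geq1$. The cone of $\mu_\xi$ has finite support, so its cohomology lies in degrees $\geq0$. This is the second statement. The last follows because $\mu_1$ is surjective.
\end{proof}

\begin{corollary}\label{cor:embedding}
The algebra $\Lambda(U)$ has global dimension three for every nonempty affine open $U\subseteq Y$. The functor $\RG\colon D^b(Y,\Lambda)\to D^b(A)$ is fully faithful, with left adjoint $\Lambda\Lotimes_A-$. The functor $\cE\mapsto\RG(Y,\cR\otimes\cE)$ is fully faithful on perfect complexes.
\end{corollary}

\begin{proof}
The complex $\cK_1(U\times U)$ is a resolution of $\Lambda(U)$ by projective bimodules of length three, so the global dimension is at most three. Equality holds because $\Lambda$ is Morita equivalent to $\cO_Y$ on $Y^\circ$.

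Let $p_1,p_2\colon Y\times Y\to Y$ be the projections. For $\cN\in D^b(Y,\Lambda)$, the counit of the adjunction is the map
\[
\Lambda\Lotimes_A\RG(\cN)=\mathbf{R}p_{1*}\big(\cK_1\otimes_{p_2^{-1}\Lambda}p_2^{-1}\cN\big)\longrightarrow\cN
\]
induced by $\mu_1$. The terms of $\cK_1$ and the sheaf $\Delta_*\Lambda$ are flat over $p_2^{-1}\Lambda$, so the counit is an isomorphism by Theorem~\ref{thm:diagonal}.

Finally, let $e\in\Lambda$ be the projection onto $\cR^G=\cO_Y$. Then $\cR=\Lambda e$ and $e\Lambda e=\cO_Y$, so $\cR\otimes-$ embeds the perfect complexes on $Y$ in $D^b(Y,\Lambda)$.
\end{proof}

\begin{corollary}\label{cor:CM}
The sheaf $\cR$ is Cohen--Macaulay. In particular, $Y^\circ$ is the smooth locus of $Y$, and the fibres $\cR_y$ for $y\in Y^\circ$ form a flat family of $G$-constellations.
\end{corollary}

\begin{proof}
For $y\in\Sigma$ we must show that the finite-dimensional $A$-module $N=H^2_y(\cR)$ is zero. Put $\cR^D=\sHom(\cR,\omega_Y)$. By local duality, the cohomology sheaves of $\mathbf{R}\sHom(\cR,\omega_Y)$ near $y$ are $\cR^D$ in degree zero and $N^*$ in degree one, and the local cohomology of this complex at $y$ lies in degree three. Hence $H^2_y(\cR^D)\cong N^*$ as right $A$-modules.

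Let $e,e'\in\Lambda$ be the projections onto the summands $\cO_Y$ and $\omega_Y$ from Proposition~\ref{prop:R}(i). Multiplying $\mu_{\kappa^{-1}}$ by $e'$ on the left and by $e$ on the right gives a map
\[
\cK':=\Kos(\cR^D,\cR\otimes\kappa^{-1})\longrightarrow\Delta_*\sHom(\omega_Y,\omega_Y)=\cO_\Delta.
\]
It sends $e'\otimes1$ to $1$ by Proposition~\ref{prop:R}(ii), so it is a quasi-isomorphism by Theorem~\ref{thm:diagonal}. Since $\cO_Y$ has depth at least two, the K\"unneth formula and \eqref{eqn:ends} give
\[
0=H^1_{(y,y)}(\cK')=H^{-3}\Kos(N^*,N\otimes\kappa^{-1})=\Hom_A(N,N).
\]
Thus $N=0$. A Cohen--Macaulay sheaf of full support on a smooth variety is locally free. The ranks of the isotypic summands of $\cR$ can be computed over $X^\circ$, where the fibres are the regular representation.
\end{proof}

This completes the proof of Theorem~\ref{thm:introderived}.

\section{Moduli of $G$-constellations}
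In this section we derive a stability parameter from the degree function of Section~\ref{sec:optimal}, characterise the semistable constellations, and prove Theorem~\ref{thm:intromoduli}.

Let $\Theta$ be the space of $\QQ$-valued linear functions on the representation ring of $G$ that vanish on $\CC[G]$. For $\theta\in\Theta$, a finite-dimensional $A$-module $F$ is \emph{$\theta$-semistable} if $\theta(F)=0$ and $\theta(N)\geq0$ for all submodules $N$. These modules form an abelian category of finite length, whose simple objects are the \emph{$\theta$-stable} modules. We say that $\theta$ is \emph{generic} if it vanishes on no nonzero proper subrepresentation of $\CC[G]$.

We recall the following from \cite{Kin94} and \cite[Section~2]{CI04}. The space $\cM_\theta$ is the GIT quotient of the scheme of $\theta$-semistable $A$-module structures on $\CC[G]$, and it is a fine moduli space when $\theta$ is generic. If $\cF$ is the universal family on this scheme and $\cF_\rho=\Hom_G(\rho,\cF)$, then
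\[
L_\theta=\bigotimes_{\rho\in\Irr(G)}\det(\cF_\rho)^{\theta(\rho)}
\]
descends to an ample $\QQ$-line bundle on $\cM_\theta$. The coherent component $Y_\theta$ is projective and birational over $X$.

For a finite-dimensional left $A$-module $F$, define
\[
\Psi(F):=F^*\Lotimes_A\cR=\Kos(F^*,\cR)\in D^b(Y).
\]
This is a contravariant functor that takes short exact sequences to triangles. The complex $\Psi(F)$ is supported over finitely many closed points of $X$, so it has a degree, obtained by summing over these points and taking the alternating sum over its cohomology sheaves. By Theorem~\ref{thm:diagonal}, restricted to $\{y\}\times Y$,
\begin{equation}\label{eqn:points}
\Psi(\cR_y)\cong\cO_y\cong\Psi(\cR_y\otimes\kappa)\qquad\text{for }y\in Y^\circ.
\end{equation}

The algebra $A$ is positively graded and has finite global dimension, so the modules $A\otimes_G\rho$ for $\rho\in\Irr(G)$ form a basis of $K_0(A)$. Write
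\[
[\RG(Y,\cR\otimes H^m)]=\sum_\rho c_\rho(m)[A\otimes_G\rho].
\]
Then $\chi(\Psi(F)\otimes H^m)=\sum_\rho c_\rho(m)\dim\Hom_G(\rho,F)$, so the Hilbert polynomial of $\Psi(F)$ depends only on the representation underlying $F$. By \eqref{eqn:points}, this polynomial is $1$ for every $G$-constellation. For an integer $k>0$, we may therefore define $\theta\in\Theta$ by
\begin{equation}\label{eqn:theta}
\theta(F)=-2k\,b(\Psi(F))-2a(\Psi(F)).
\end{equation}
We fix $k$ so large that $-\theta(F)$ has the same sign as $\deg\Psi(F)$ whenever $F$ is a subrepresentation of $\CC[G]$. This is possible because there are finitely many such classes.

We call $F$ \emph{punctual} if $\Psi(F)$ has finite support.

\begin{lemma}\label{lem:punctual}
Let $F$ be a punctual $A$-module. Then:
\begin{enumerate}
\item[(i)] $\Psi(F)$ is a sheaf of finite length in degree zero; and
\item[(ii)] every submodule $N\subseteq F$ satisfies $\deg\Psi(N)\leq0$, with equality if and only if $N$ is punctual.
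\end{enumerate}
\end{lemma}

\begin{proof}
The terms of $\Psi(F)$ lie in degrees $[-3,0]$, and they are Cohen--Macaulay by Corollary~\ref{cor:CM}. Thus the local cohomology of $\Psi(F)$ at any closed point lies in degrees $\geq0$, which proves (i).

For (ii), write $\Psi^i$ for the terms of $\Psi(N)$ and $\cH^i$ for its cohomology sheaves. The $\Psi^i$ are direct summands of sums of copies of $\cR$. In particular they are torsion-free, so $\cH^{-3}=0$. Over each closed point $x\in X$, the sheaf $\cH^{-2}$ is a subsheaf of $\Psi^{-2}/\Psi^{-3}$ supported on $E_x$, so it embeds in $\cH^1_x(\Psi^{-3})$. By (S), either $\cH^{-2}=0$ or $\deg\cH^{-2}<0$.

Now consider the triangle $\Psi(F/N)\to\Psi(F)\to\Psi(N)$. It shows that $\cH^0$ has finite length, and that $\cH^{-1}$ agrees with $\cH^0\Psi(F/N)$ off a finite set. The latter is a quotient of a sum of copies of $\cR$, so $\deg\cH^{-1}\geq0$ by (Q). Therefore
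\[
\deg\Psi(N)=\deg\cH^{-2}-\deg\cH^{-1}\leq0.
\]
Equality holds if and only if both terms vanish, that is, if and only if $\cH^{-2}$ and $\cH^{-1}$ have finite length.
\end{proof}

It follows that a punctual constellation is $\theta$-semistable, that its subquotients in the category of $\theta$-semistable modules are punctual, and that $\Psi$ is an exact functor from these subquotients to sheaves of finite length. The converse is also true:

\begin{proposition}\label{prop:semistable}
A $G$-constellation $F$ is $\theta$-semistable if and only if $\Psi(F)\cong\cO_y$ for some closed point $y\in Y$.
\end{proposition}

\begin{proof}
Let $F$ be $\theta$-semistable. The Hilbert polynomial of $\Psi(F)$ is $1$, so by Lemma~\ref{lem:punctual}(i) it suffices to show that $F$ is punctual. For $y\in Y^\circ$, the derived fibre of $\Psi(F)$ at $y$ is $\Kos(F^*,\cR_y)$. By \eqref{eqn:ends}, its cohomology groups in degrees $0$ and $-3$ are
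\begin{equation}\label{eqn:twohoms}
\Hom_A(\cR_y,F)^*\qquad\text{and}\qquad\Hom_A(F,\cR_y\otimes\kappa).
\end{equation}
We claim that both vanish for all but finitely many $y$.

Let $I$ be the image of a nonzero map $\cR_y\to F$ or $F\to\cR_y\otimes\kappa$. All of these constellations are $\theta$-semistable by \eqref{eqn:points}, and hence so is $I$. As a quotient of $\cR_y$ or a submodule of $\cR_y\otimes\kappa$, the module $I$ is punctual and $\Psi(I)$ is supported at $y$. Moreover $\Psi(I)\neq0$, because one of the groups \eqref{eqn:twohoms} remains nonzero when $F$ is replaced by $I$. So $I$ has a $\theta$-stable factor $I_0$ for which the support of $\Psi(I_0)$ is exactly $\{y\}$. This $I_0$ is one of the finitely many stable factors of $F$, and the claim follows.

Thus, on a cofinite open subset of $Y^\circ$, the complex $\Psi(F)$ is locally a complex of vector bundles in degrees $-2$ and $-1$. It is generically exact, so on this open set it is the shift of a sheaf that is either zero or of pure dimension two. The second case is excluded because $a(\Psi(F))=0$.
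\end{proof}

The proposition has a version in families. Let $\cF$ be a family of $\theta$-semistable constellations on a scheme $T$ of finite type. Then $\Kos(\cF^\vee,\cR)$ is a bounded complex of $T$-flat coherent sheaves on $T\times Y$, and its restriction to each fibre is a sheaf of length one in degree zero. Hence it is quasi-isomorphic to a $T$-flat sheaf with fibres of length one. The support of this sheaf is proper over $T$, because $f$ is proper and the support of $\cF$ in $T\times X$ is finite over $T$. Therefore
\begin{equation}\label{eqn:graph}
\Kos(\cF^\vee,\cR)\cong(\mathrm{id},p_T)_*\cN
\end{equation}
for a morphism $p_T\colon T\to Y$ and a line bundle $\cN$ on $T$. This construction commutes with base change, so it defines a morphism $p\colon\cM_\theta\to Y$.

\begin{theorem}\label{thm:coherent}
The morphism $p$ restricts to an isomorphism $Y_\theta\to Y$ over $X$, and $L_\theta\cong p^*H^{2k}$.
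\end{theorem}

\begin{proof}
By \eqref{eqn:points}, the morphism $p$ sends the class of $\cR_y$ to $y$ for all $y\in Y^\circ$. So it restricts to a projective birational morphism $Y_\theta\to Y$ over $X$.

Let $\cF$ be the universal family on the scheme $T$ of $\theta$-semistable module structures on $\CC[G]$. Tensor \eqref{eqn:graph} with $H^m$ and push forward to $T$. This gives $\cF^\vee\Lotimes_A\RG(Y,\cR\otimes H^m)\cong\cN\otimes p_T^*H^m$. Taking determinants, we obtain
\[
\bigotimes_\rho\det(\cF_\rho)^{-c_\rho(m)}\cong\cN\otimes p_T^*H^m,
\]
equivariantly for the base change group. By \eqref{eqn:theta},
\[
\theta(\rho)=-k\big(c_\rho(1)-c_\rho(-1)\big)-\big(c_\rho(1)+c_\rho(-1)-2c_\rho(0)\big).
\]
In the corresponding product of line bundles the powers of $\cN$ cancel, leaving $L_\theta\cong p^*H^{2k}$. Since $L_\theta$ is ample, $Y_\theta\to Y$ contracts no curve. It is therefore finite and birational, and it is an isomorphism because $Y$ is normal.
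\end{proof}

\begin{theorem}\label{thm:fine}
If $Y$ is smooth, there is a generic $\theta'\in\Theta$ such that the family $\cR$ induces an isomorphism $Y\to\cM_{\theta'}$.
\end{theorem}

\begin{proof}
Here $Y=Y^\circ$ by Corollary~\ref{cor:CM}. Define $\eta\in\Theta$ by $\eta(F)=\dim F-|G|\,\chi(\Psi(F))$. Let $N\subset\cR_y$ be a nonzero proper submodule with $\theta(N)=0$. Then $N$ and $\cR_y/N$ are punctual, and there is an exact sequence
\[
0\longrightarrow\Psi(\cR_y/N)\longrightarrow\cO_y\longrightarrow\Psi(N)\longrightarrow0.
\]
The first term is nonzero by \eqref{eqn:ends}, because $\Hom_A(\cR_y,\cR_y/N)\neq0$. Hence $\Psi(N)=0$ and $\eta(N)=\dim N>0$.

For small $\varepsilon>0$, the parameter $\theta'=\theta+\varepsilon\eta$ therefore has two properties: every $\cR_y$ is $\theta'$-stable, and $\theta'$ is negative on every subrepresentation of $\CC[G]$ on which $\theta$ is negative. These amount to finitely many strict inequalities, so we may perturb $\theta'$ to make it generic.

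The first property gives a morphism $\iota\colon Y\to\cM_{\theta'}$. The second implies that the tautological family $\cF$ on $\cM_{\theta'}$ is $\theta$-semistable, so \eqref{eqn:graph} gives a morphism $q\colon\cM_{\theta'}\to Y$ and a line bundle $\cN$. We have $q\circ\iota=\mathrm{id}$ by \eqref{eqn:points}. Restricting \eqref{eqn:graph} to the graph of $q$ gives an isomorphism $\cF^\vee\otimes_Aq^*\cR\cong\cN$, and hence an $A$-linear map $q^*\cR\to\cF\otimes\cN$ that is nonzero on every fibre. A nonzero map between $\theta'$-stable constellations is invertible, so this map is an isomorphism. Since $\cM_{\theta'}$ is a fine moduli space, $\iota\circ q=\mathrm{id}$.
\end{proof}

We finish with the contractions of $Y$. The limiting argument below is also used for crepant resolutions in \cite[Lemma~3.2]{Nim26}, following \cite{Yam22}.

\begin{theorem}\label{thm:contraction}
Let $Y'$ be a normal variety, projective and birational over $X$, through which $f$ factors. Then $Y'$ is isomorphic over $X$ to the normalisation of $Y_\zeta$ for some $\zeta\in\Theta$.
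\end{theorem}

\begin{proof}
The generic parameters form finitely many open rational polyhedral cones $\mathfrak c$, whose closures cover $\Theta$, and the moduli space is constant on each of them. Choose a smooth variety $\widetilde Y$, projective and birational over $X$, that dominates $Y$ and the coherent component for each $\mathfrak c$. The determinants of the tautological bundles for $\mathfrak c$ define a linear map $\ell_{\mathfrak c}\colon\Theta\to N^1(\widetilde Y/X)_\QQ$. For $\zeta\in\overline{\mathfrak c}$, the tautological family is $\zeta$-semistable. It defines a birational morphism $\widetilde Y\to Y_\zeta$, under which $L_\zeta$ pulls back to $\ell_{\mathfrak c}(\zeta)$.

Since $H$ was an arbitrary very ample line bundle, Theorem~\ref{thm:coherent} shows that $\bigcup_{\mathfrak c}\ell_{\mathfrak c}(\overline{\mathfrak c})$ contains the pullback of every ample class on $Y$. This set is a finite union of closed rational polyhedral cones, so it also contains the pullback of every rational nef class on $Y$. In particular, the pullback of an ample class on $Y'$ equals $\ell_{\mathfrak c}(\zeta)$ for some $\mathfrak c$ and some $\zeta\in\overline{\mathfrak c}$. The morphisms from $\widetilde Y$ to $Y'$ and to $Y_\zeta$ then contract the same curves, so they have the same Stein factorisation.
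\end{proof}

\begin{remark}
For surfaces, the coherent components include all normal models dominated by the maximal resolution \cite{Ish20,Nim26}. We do not know whether the analogous statement holds for threefolds. Our construction of $\psi$ depends on the inequality \eqref{eqn:twist}, which can fail on a model that is not minimal.
\end{remark}

\section{Examples}
The first example computes $\cR$ in the simplest case. The second explains why Theorem~\ref{thm:introderived} is stated for a sheaf of algebras rather than for a canonical stack.

\begin{example}\label{exa:scalars}
Let $G$ be the group of scalar matrices of order $r$. For $r=2$ the singularity is terminal, so $Y=X$, $\cR=S$ and $\theta=0$. For generic parameters the coherent component is the blow-up of $X$, which is not minimal.

For $r\geq3$, the minimal model is the total space of $\cO_{\mathbb P^2}(-r)$. Let $E$ be the zero section and take $H=\cO(1)$. Then $b(\cO_E(i))=i+\frac32$, so $\cO_Y(i)$ satisfies (Q) if and only if $i\geq-1$, and it satisfies (S) if and only if $i-r\leq-2$. Hence
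\[
\cR=\cO_Y(-1)\oplus\cO_Y\oplus\cdots\oplus\cO_Y(r-2),
\]
which contains $\cO_Y$ and $\omega_Y=\cO_Y(r-3)$ as Proposition~\ref{prop:R} requires. For $r\geq4$ we have $H^2(Y,\Lambda)\neq0$, so $\cR$ is not a tilting bundle.
\end{example}

\begin{example}\label{exa:nonquotient}
Let $\epsilon$ be a primitive cube root of unity. Let $G$ be the group of order $18$ generated by
\[
G_1=\big\{\diag(\epsilon^i,\epsilon^j,\epsilon^l)\mid i+j+2l\equiv0\bmod3\big\}
\]
and the involution $\gamma(x_1,x_2,x_3)=(-x_2,-x_1,-x_3)$. We show that $X$ has a minimal model with a singular point that is not a quotient singularity.

The monomials
\[
u=x_1^2x_3/x_2,\qquad v=x_2^2x_3/x_1,\qquad s=x_1x_2/x_3,\qquad t=x_3^3
\]
generate the lattice of $G_1$-invariant Laurent monomials, and they satisfy $uv=st$. The toric variety $U_1=\{uv=st\}$ corresponds to the cone spanned by $(2,1,0)$, $(1,2,0)$, $(1,0,1)$ and $(0,1,1)$, so it maps birationally to $V/G_1$. The involution acts by $(u,v,s,t)\mapsto(v,u,-s,-t)$ and fixes only the origin. Therefore $U=U_1/\gamma$ maps birationally to $X$, and its only singular point is the terminal singularity
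\[
\{4st+z^2-w^2=0\}\big/\tfrac12(1,1,1,0),\qquad z=u-v,\quad w=u+v,
\]
of type $cA/2$ \cite{Rei87}. The variety $U$ is $\QQ$-factorial, because $\gamma$ acts by $-1$ on $\operatorname{Cl}(U_1)\cong\ZZ$. Its singular point is not a quotient singularity, because the index one cover is an ordinary double point.

The form $\Omega=x_3\,dx_1\wedge dx_2\wedge dx_3$ is $G_1$-invariant, generates $\omega_{U_1}$ and satisfies $\gamma^*\Omega=-\Omega$. So $\Omega^2$ generates $\cO_U(2K_U)$. We claim that $\Omega^2$ is regular along every prime divisor $E$ over $X$. Extend $\ord_E$ to a $\QQ$-valued valuation $\nu$ of $\CC(V)$. The claim is clear if this extension is unramified. Otherwise, the inertia group has a generator $g\neq1$ that acts on the initial term of a function of value $\alpha$ by $e^{2\pi i\alpha}$. Choose eigenvectors $\ell_1,\ell_2$ and $\ell_3=x_3$ of $g$ in $V^*$, with eigenvalues $e^{2\pi i\alpha_j}$ for $0\leq\alpha_j<1$. Then $\nu(\ell_j)\geq\alpha_j$. The form $\Omega/(\ell_1\ell_2\ell_3^2)$ has at worst logarithmic poles, so
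\[
1+\tfrac12\ord_E(\Omega^2)\geq\alpha_1+\alpha_2+2\alpha_3.
\]
For $g\in G_1$, the right-hand side is a positive integer. For $g\notin G_1$, it is congruent to $\frac12$ modulo $\ZZ$, and it exceeds $\frac12$ because $\alpha_1-\alpha_2=\pm\frac12$ and $\alpha_3>0$. This proves the claim.

Now embed $U$ as an open subset of a variety $Y_1$ that is projective over $X$ and smooth at every point outside $U$. Then $2K_{Y_1}$ is linearly equivalent to the effective divisor of $\Omega^2$, which is disjoint from $U$. Each step of the minimal model program over $X$ contracts only curves in the support of this divisor. Hence $U$ is an open subset of a minimal model $Y$ of $X$. Theorems~\ref{thm:intromoduli} and~\ref{thm:introderived} apply to $Y$, although $Y$ is not the coarse space of an orbifold.
\end{example}

\end{document}
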